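# Boundary value problems under a small Carleson condition, without $p$-ellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dindoš and Pipher solved the $L^p$ regularity problem for complex coefficient equations satisfying a small Carleson condition, for $p$ in the range of $p$-ellipticity of a normal form of the matrix. We remove both $p$-ellipticity and the normal form. For every elliptic system in a half-space and every $1<p<\infty$, the $L^p$ regularity and Neumann problems and the $L^{p'}$ Dirichlet problem are solvable once the Carleson norm of the squared oscillation of the coefficients is at most $c/p^2$. This rate is optimal. We also show that, unlike for real equations, a finite Carleson norm does not imply solvability of the Dirichlet or regularity problem for any exponent.

## 1. Introduction

### 1.1. Setting

Let $d\ge1$ and $\Omega=\mathbb R^d\times(0,\infty)$, with points $X=(x,t)$. We consider systems
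$$\operatorname{div}A\nabla u=0,\qquad u:\Omega\to\mathbb C^\nu .$$
Here $A(X)$ is a linear map on $(\mathbb C^\nu)^{d+1}$, measurable in $X$, with $|A|\le\Lambda$. The case $\nu=1$ is a single equation with complex coefficients. We write $\xi=(\xi_\parallel,\xi_\perp)$ for the $x$ and $t$ components.

Let $\mathcal E$ be the space of locally integrable $u$ with $\nabla u\in L^2(\Omega)$. Let $\mathcal V_D\subset\mathcal E$ consist of the functions with zero trace, and let $\mathcal V_N$ be $\mathcal E$ modulo constants. Our ellipticity condition is
$$\operatorname{Re}\int_\Omega A\nabla\varphi\cdot\overline{\nabla\varphi}\ \ge\ \lambda\int_\Omega|\nabla\varphi|^2\qquad(\varphi\in\mathcal V),\tag{1}$$
with $\mathcal V=\mathcal V_D$ for the Dirichlet and regularity problems and $\mathcal V=\mathcal V_N$ for the Neumann problem. Ordinary pointwise ellipticity implies both.

Write $\langle F\rangle_S$ for the average of $F$ over $S$, and $\operatorname{osc}(F,S)=\langle|F-\langle F\rangle_S|^2\rangle_S^{1/2}$. Let $W(X)=B(X,t/2)$, and put
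$$\tilde NF(x)=\sup_{|y-x|<t}\langle|F|^2\rangle_{W(y,t)}^{1/2},\qquad 
\mathcal CG(x)=\sup_{\Delta\ni x}\Big(\frac1{|\Delta|}\int_\Delta\int_0^{r(\Delta)}|G|^2\,\frac{dt\,dy}t\Big)^{1/2}.$$
Here $\Delta$ runs over balls in $\mathbb R^d$, and $r(\Delta)$ is the radius. Let $M$ be the Hardy–Littlewood maximal operator and $M_rf=(M|f|^r)^{1/r}$.

An *energy solution* is a weak solution $u\in\mathcal E$. It has a trace $f$ and a weak conormal derivative $g$. As in [DP2], solvability means that the relevant estimate holds for all energy solutions:
$$(D)_p:\ \|\tilde Nu\|_p\le C\|f\|_p,\qquad (R)_p:\ \|\tilde N\nabla u\|_p\le C\|\nabla f\|_p,\qquad (N)_p:\ \|\tilde N\nabla u\|_p\le C\|g\|_p .$$
For $p\le1$, the right sides of $(R)_p$ and $(N)_p$ are taken in the Hardy space $H^p$.

The Dahlberg–Kenig–Pipher (DKP) condition says that $d\mu_A=t\sup_{W(X)}|\nabla A|^2\,dX$ has finite Carleson norm $\|\mu_A\|$. We use the weaker quantity
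$$\kappa(A)=\|\mathcal C\omega_A\|_\infty,\qquad \omega_A(X)=\operatorname{osc}(A,W(X)).$$
It satisfies $\kappa(A)\le C\|\mu_A\|^{1/2}$, and it can be small for discontinuous $A$.

### 1.2. Previous results

*Real scalar equations.* For a given $1<p<\infty$, a sufficiently small Carleson norm gives $(D)_p$ (Dindoš–Petermichl–Pipher [DPP]) and $(R)_p$, $(N)_p$ (Dindoš–Pipher–Rule [DPR]). A finite norm gives $(D)_p$ for some $p$ (Kenig–Pipher [KP]) and $(R)_p$ for some $p$ (Dindoš–Hofmann–Pipher [DHP]; Mourgoglou–Poggi–Tolsa [MPT]). A finite norm also gives $(N)_p$ for some $p$ when $d=1$ [DHP]. Mourgoglou [Mo] recently showed that this last statement is false for $d\ge2$.

*Complex scalar equations.* Dindoš and Pipher first put the equation in a normal form with a drift term, in which the $t$-row of the matrix is real and $A_{\perp\perp}=1$. Let $(p_0,p_0')$ be the interval on which that matrix is $p$-elliptic. It equals $(1,\infty)$ only for real matrices. Under a small Carleson condition they prove, in [DP1, DP2]:

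- $(R)_p$ for $p_0<p<p_0'$;
- $(D)_p$ for $p_0<p<p_0'd/(d-p_0')$, with upper limit $\infty$ if $p_0'\ge d$.

Their proof uses the Carleson condition both for the normal form and, in [DP2, §3], for the divergence form matrix. We need it only for the latter. Perturbation and extrapolation results, also under $p$-ellipticity, are in [DP3, DP4].

*Systems.* Under small Carleson conditions and structural assumptions, Dindoš–Hwang–Mitrea [DHM] and Dindoš [D] obtain $(D)_p$ in a range starting just below $2$. The regularity problem is treated in [D] at exponents near $2$. Dindoš–Li–Pipher [DLP] extrapolate $(D)_p$ for $p$-elliptic systems.

The theories in [AA, HMM] concern a different class, namely small perturbations of a fixed $t$-independent matrix. Small $\kappa(A)$ does not force $A$ to be close to such a matrix.

### 1.3. New results

**Theorem 1.** *There is $c_0=c_0(d,\nu,\lambda,\Lambda)>0$ with the following property. Suppose that $4d\le q<\infty$ and $\kappa(A)\le c_0/q$.*

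1. *If (1) holds on $\mathcal V_D$, then $(R)_p$ holds whenever*
$$\frac1q\le\frac1p<1+\frac1d-\frac1q .$$
*In particular it holds for $1\le p\le q$.*
2. *If (1) holds on $\mathcal V_N$, then $(N)_p$ holds in the same range.*
3. *If (1) holds on $\mathcal V_D$, then every energy solution satisfies $\tilde Nu\le C\,M_{q'}f$ pointwise. Hence $(D)_p$ holds for $q'<p\le\infty$.*

*The constants depend only on $d,\nu,\lambda,\Lambda,p,q$.*

Thus, for any $1<p<\infty$, the condition $\|\mu_A\|\le c/p^2$ gives $(R)_p$, $(N)_p$ and $(D)_{p'}$. When $t|\nabla A|$ is bounded, interior Schauder estimates and change of aperture allow $\tilde N$ to be replaced by the pointwise nontangential maximal function in these three estimates. This covers the $L^p$-averaged maximal functions of [DP2], and $(D)_\infty$ becomes the Agmon–Miranda maximum principle.

**Theorem 2.** *Let $\nu=1$ and $d\ge1$.*

*(a) For every sufficiently large $p$ there are real matrices $A_1,A_2\in C^\infty(\Omega)$ with $\|A_j-I\|_\infty+\|\mu_{A_j}\|^{1/2}\le C_d/p$ such that*
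$$(R)_p\text{ fails for }A_1,\qquad (D)_{p'}\text{ fails for }A_1^*,\qquad (N)_p\text{ fails for }A_2.\tag{2}$$

*(b) For every $\varepsilon>0$ there are complex matrices $A_1,A_2\in C^\infty(\Omega)$ with*
$$|A_j-I|+t|\nabla A_j|\le\varepsilon,\qquad \|\mu_{A_j}\|<\infty,$$
*such that (2) holds for every $1\le p<\infty$. Moreover $(A_1\xi)_\perp=\xi_\perp$, and $\sup_{W(X)}|A_1-I|^2\,dX/t$ is a Carleson measure.*

Part (a) is a version of the familiar corner singularity. It shows that the rate in Theorem 1 is optimal.

In part (b), $A_1$ is already in normal form, and for small $\varepsilon$ it is $p$-elliptic on any prescribed compact subinterval of $(1,\infty)$. So $p$-ellipticity is unnecessary when the Carleson norm is small, and insufficient when it is not. Part (b) also shows that the theorems of [KP, DHP, MPT], and the Fefferman–Kenig–Pipher perturbation theorem [FKP], fail for complex coefficients. In view of [Mo], the failure of the Neumann problem under a finite Carleson norm is new only for $d=1$.

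**Method and credit.** Instead of integrating by parts against $|u|^{p-2}\bar u$, we use Campanato-type excess decay. David, Li and Mayboroda [DLM] used excess decay to prove Carleson estimates for positive solutions of real equations. Bortz, Toro and Zhao [BTZ] converted those estimates into information on elliptic measure; see also [BES]. We replace positivity by an absorption argument, based on Littlewood–Paley theory for the boundary trace of $(\nabla_xu,(A\nabla u)_\perp)$. Small exponents are reached through atoms, as in Dahlberg–Kenig [DK]. The examples build the coefficients from a prescribed boundary flux, in the spirit of [CFK, FKP].

## 2. Preliminaries

In Sections 2–4, constants depend only on $d,\nu,\lambda,\Lambda$. In particular they do not depend on $p$. Put $\kappa=\kappa(A)$, which we may assume is at most $1$, and $\sigma=(d+1)/2$.

Let $T(x,r)=\Delta(x,r)\times(0,r)$, $\Delta_r=\Delta(0,r)$ and $T_r=T(0,r)$. Write $\varphi_r=r^{-d}\varphi(\cdot/r)$. Fix $\chi\in C_c^\infty([0,1))$ with $\chi=1$ on $[0,1/2]$. Define
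$$m_F(x,r)=\langle|F|^2\rangle_{T(x,r)}^{1/2},\qquad o_F(x,r)=\operatorname{osc}(F,T(x,r)),$$
$$\mathcal N^RF(x)=\sup_{r\le R}m_F(x,r),\qquad \mathcal NF(x)=\sup_{r>0}m_F(x,r),\qquad N_*G(x)=\sup_{|y-x|<t}|G(y,t)|.$$
If $T(x,r)\subset T(y,s)$, then $m_F(x,r)\le(s/r)^\sigma m_F(y,s)$, and likewise for $o_F$. Consequently
$$\tilde NF+N_*m_F\le C\mathcal NF,\qquad o_F(x,r)\le C\,\mathcal Co_F(x).\tag{3}$$

**Lemma 3.** *If $F$ is square integrable on bounded subsets of $\Omega$, then $\mathcal Co_F\le C\,\mathcal C\omega_F$.*

*Proof.* Let $F_1(X)=\int\eta(Z)F(X+tZ)\,dZ$, where $\eta\in C_c^\infty(B(0,1/8))$ has integral $1$. For $Y\in B(X,t/8)$,
$$|F_1(Y)-\langle F\rangle_{W(X)}|+t|\nabla F_1(Y)|\le C\omega_F(X).$$
In particular $\langle|F-F_1|^2\rangle_{B(X,t/8)}\le C\omega_F(X)^2$. By Fubini's theorem,
$$\int_{T(x,r)}\big(|F-F_1|^2+t^2|\nabla F_1|^2\big)\le C\int_{T(x,2r)}\omega_F^2 .$$
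Apply Hardy's inequality $\int_0^r|h|^2\le C\int_0^rt^2|h'|^2+C\int_{r/2}^r|h|^2$ to $F_1$ minus its mean over the top half of $T(x,r)$. Then use Poincaré's inequality on that half. This gives
$$o_F(x,r)^2\le Cr^{-d-1}\int_{T(x,2r)}\omega_F^2 .$$
Integrate against $dx\,dr/r$ and use $\int_{t/2}^\infty r^{-2}dr=2/t$. ∎

With $\alpha=o_A$, Lemma 3 and (3) give $\alpha\le C\kappa$ and $\mathcal C\alpha\le C\kappa$. Carleson's embedding lemma, applied to the restriction of $G$ to each cylinder, therefore gives
$$\mathcal C(\alpha G)\le C\kappa\,M_2(N_*G).\tag{4}$$

Fix a real radial $\psi\in C_c^\infty(\Delta_{1/4})$ of mean zero with $\int_0^\infty\hat\psi(t\xi)^2\,dt/t=1$ for $\xi\ne0$. Define $\phi$ by $\hat\phi(\xi)=1-\int_0^1\hat\psi(t\xi)^2\,dt/t$. Then $\phi\in C_c^\infty(\Delta_{1/2})$ is radial, $\int\phi=1$, and
$$\phi_\delta=\phi+\int_\delta^1\psi_t*\psi_t\,\frac{dt}t .\tag{5}$$
For bounded $G$ with compact support in $\Omega$ and $4\le p<\infty$,
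$$\Big\|\int_0^\infty\psi_t*G(\cdot,t)\,\frac{dt}t\Big\|_p\le Cp\,\|\mathcal CG\|_p .\tag{6}$$
To see this, pair with $h\in L^{p'}$. The Coifman–Meyer–Stein inequality [CMS, Theorem 1] gives
$$\iint|G|\,|\psi_t*h|\,\frac{dx\,dt}t\le C\int\mathcal CG\cdot S_\psi h,$$
where $S_\psi$ is the conical square function. This operator is of weak type $(1,1)$ and bounded on $L^2$. By Marcinkiewicz interpolation its norm on $L^{p'}$ is at most $Cp$.

Let $V$ be a divergence-free $L^2$ field in a cylinder $T$ with base $\Delta$. Its *normal trace* is the distribution $\tau$ on $\Delta$ given by
$$\langle\tau,\Phi(\cdot,0)\rangle=-\int_TV\cdot\nabla\Phi,\qquad\Phi\in C_c^\infty(T\cup\Delta).$$

**Lemma 4.** *If $T(x,r)\subset T$ and $\varphi\in C_c^\infty(\Delta_1)$, then*
$$\Big|\varphi_r*\tau(x)-\langle V_\perp\rangle_{T(x,r)}\int\varphi\Big|\le C\|\varphi\|_{C^1}\,o_V(x,r).$$

*Proof.* Take $\Phi(y,t)=\varphi_r(x-y)\chi(t/r)$. Then $-\int\nabla\Phi=(\int\varphi)\mathbf e_\perp$. So the left side equals $|\int(V-\langle V\rangle_{T(x,r)})\cdot\nabla\Phi|$, and $|\nabla\Phi|\le C\|\varphi\|_{C^1}r^{-d-1}$. ∎

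## 3. Excess decay

We treat the cases D ($\mathcal V=\mathcal V_D$) and N ($\mathcal V=\mathcal V_N$) together. For a cylinder $T$ with base $\Delta$, let $\mathcal V(T)$ be the $W^{1,2}$ closure of $C_c^\infty(T)$ in case D, and of $C_c^\infty(T\cup\Delta)$ in case N.

We call $w\in W^{1,2}(T)$ a *solution in $T$ with source $H$* if
$$\int_T(A\nabla w-H)\cdot\overline{\nabla\varphi}=0\qquad(\varphi\in\mathcal V(T))$$
and, in case D, $w=0$ on $\Delta$. It is *homogeneous* if $H=0$.

Caccioppoli's inequality holds up to $\Delta$: test with $\eta^2w$ and apply (1) to $\eta w$. Also, apply (1) to $e^{ikt}\varphi$ with $\varphi\in C_c^\infty(\Omega)$ and let $k\to\infty$. This gives $\operatorname{Re}A_{\perp\perp}\ge\lambda$ a.e. Hence all averages of $A_{\perp\perp}$ have inverses bounded by $1/\lambda$.

**Lemma 5.** *There is $C_1$ such that for each $\theta\in(0,1/4)$ there is $\varepsilon_\theta>0$ with the following property. If $\alpha(x,r)\le\varepsilon_\theta$ and $z$ is a homogeneous solution in $T(x,r)$, then*
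$$o_{\nabla z}(x,\theta r)\le C_1\theta\,m_{\nabla z}(x,r).$$

*Proof.* Rescale to $T_1$. First let the coefficients be constant and satisfy (1) on $\mathcal V(T_1)$. Tangential difference quotients and Caccioppoli's inequality bound every $\nabla_x^k\nabla z$ in $L^2(T_{3/4})$. The equation and the invertibility of $A_{\perp\perp}$ then bound all other derivatives. So $\sup_{T_{1/2}}|\nabla^2z|\le Cm_{\nabla z}(0,1)$, and the conclusion holds with some constant $C_2$ for all $\theta$.

Set $C_1=C_2+1$. If the lemma fails for some $\theta$, there are coefficients $A_j$ and solutions $z_j$ with
$$o_{A_j}(0,1)\to0,\qquad m_{\nabla z_j}(0,1)=1,\qquad o_{\nabla z_j}(0,\theta)>C_1\theta .$$
In case N, normalize $z_j$ to have mean zero. Along a subsequence, $A_j$ converges a.e. in $T_1$ to a constant $A_0$, and $z_j\to z$ weakly in $W^{1,2}(T_1)$ and strongly in $L^2(T_1)$.

By dominated convergence, $A_0$ satisfies (1) on $\mathcal V(T_1)$, and $z$ is a homogeneous solution for $A_0$. The difference $z_j-z$ is a solution for $A_j$ with source $(A_0-A_j)\nabla z$, which tends to $0$ in $L^2$. Caccioppoli's inequality gives $\nabla z_j\to\nabla z$ in $L^2(T_{1/2})$. Thus $C_1\theta\le o_{\nabla z}(0,\theta)\le C_2\theta$, a contradiction. ∎

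For a solution $w$ with source $H$, write
$$E=\nabla w,\qquad J=AE-H,\qquad m=m_E,\qquad\beta=o_E,\qquad e=\alpha m+o_H .$$
A bar over $A,E,H,J$ denotes the average over $T(x,r)$. Since $AE-\bar A\bar E=A(E-\bar E)+(A-\bar A)\bar E$,
$$o_J+|\bar J-\bar A\bar E+\bar H|\le C(\beta+e).\tag{7}$$
We apply Lemma 4, componentwise, to the divergence-free fields
$$V=J\qquad\text{and}\qquad V=(\partial_jw)\,\mathbf e_\perp-(\partial_tw)\,\mathbf e_j\quad(1\le j\le d).\tag{8}$$
All of them satisfy $o_V\le C(\beta+e)$. Their normal components make up $J_\perp$ and $E_\parallel$. In case N the normal trace of $J$ vanishes. In case D the normal traces of the other fields vanish.

**Lemma 6.** *There are $\theta\in(0,1/4)$ and $\kappa_0>0$ such that, if $\kappa\le\kappa_0$, every solution in $T(x,r)$ with source $H$ satisfies*
$$\beta(x,\theta r)\le\tfrac12\beta(x,r)+Ce(x,r).$$

*Proof.* Quantities without arguments are evaluated at $(x,r)$. Define a constant $P\in(\mathbb C^\nu)^{d+1}$ as follows:

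- in case D, $P=(0,\bar E_\perp)$;
- in case N, $P_\parallel=\bar E_\parallel$, and $P_\perp$ is determined by $(\bar AP)_\perp=\bar H_\perp$.

Lemma 4 gives $|\bar E_\parallel|\le C\beta$ in case D, and $|\bar J_\perp|\le C(\beta+e)$ in case N. Using (7), we get $|P-\bar E|\le C(\beta+e)$ in both cases.

The constant field $\bar AP-\bar H$ annihilates the gradients of functions in $\mathcal V(T(x,r))$. In case N this is because its normal component is zero. Hence $z=w-P_\parallel\cdot x-P_\perp t$ is a solution with source
$$H'=(H-\bar H)-(A-\bar A)P .$$
Since $\beta\le m$ and $\alpha\le C$, we have $m_{H'}\le o_H+\alpha|P|\le Ce$.

The Lax–Milgram lemma gives a solution $z'\in\mathcal V(T(x,r))$ with source $H'$ and $m_{\nabla z'}\le Ce$. Then $z-z'$ is homogeneous, and $m_{\nabla(z-z')}\le C(\beta+e)$. If $\alpha\le\varepsilon_\theta$, Lemma 5 yields
$$\beta(x,\theta r)\le C\theta(\beta+e)+C\theta^{-\sigma}e,$$
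with $C$ independent of $\theta$. Fix $\theta$ with $C\theta\le1/2$, and then choose $\kappa_0$. ∎

## 4. The main estimate

Let $H$ be square integrable on bounded subsets of $\Omega$, and put $\mathfrak h=\mathcal NH+\mathcal Co_H$.

**Proposition 7.** *There is $c_0>0$ such that, if $4\le p<\infty$ and $p\kappa\le c_0$, every solution $w$ in $T(x_0,4R)$ with source $H$ satisfies*
$$\|\mathcal N^R\nabla w\|_{L^p(\Delta(x_0,R))}\le Cp\,\big(R^{d/p}\,m_{\nabla w}(x_0,4R)+\|\mathfrak h\|_p\big).$$

*Proof.* Take $c_0\le\kappa_0$. For $0<\delta<1$ let $n_\delta(x)=\sup_{\delta\le r\le1}m(x,r)$. In Steps 1 and 2 we assume that $w$ is a solution in $T_8$, and we prove
$$\|n_\delta\|_{L^p(\Delta_1)}\le Cp\,\|b\|_p,\qquad b=\mathfrak h+\mathbf 1_{\Delta_4}\big(\kappa n_\delta+m(0,8)\big).\tag{9}$$

*Step 1: the excess.* Let $Z=\Delta_3\times[\delta,1]$. On $Z$ we have $e(x,r)\le Cb(x)$. Also
$$N_*(\mathbf 1_Zm)\le C\mathbf 1_{\Delta_4}\big(n_\delta+m(0,8)\big),$$
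so (4) gives $\mathcal C(\mathbf 1_Ze)\le CM_2b$.

For $x\in\Delta_3$ and $\theta\le r\le1$ we have $\beta(x,r)\le Cm(0,8)$. Iterating Lemma 6 gives $\beta(x,r)\le Cb(x)$ on all of $Z$.

Now let $\delta\le s\le1$. Use this pointwise bound for $r\ge\theta s$, and the square of the inequality in Lemma 6 for $r<\theta s$. We obtain
$$\int_\delta^s\beta(x,r)^2\frac{dr}r\le\frac12\int_\delta^s\beta(x,r)^2\frac{dr}r+C\int_\delta^se(x,r)^2\frac{dr}r+Cb(x)^2 .$$
The first term on the right is finite and can be absorbed. Hence $\Gamma=\mathbf 1_Z(\beta+e)$ satisfies
$$\Gamma(x,r)\le Cb(x),\qquad\mathcal C\Gamma\le CM_2b.\tag{10}$$

*Step 2: the averages.* Let $V$ be one of the fields (8), with normal trace $\tau$. By (5), on $\Delta_2$ we have
$$\phi_\delta*\tau=\phi*\tau+\int_0^\infty\psi_t*G(\cdot,t)\frac{dt}t,\qquad G(y,t)=\mathbf 1_Z(y,t)\,\psi_t*\tau(y).$$
Lemma 4 gives $|G|\le C\Gamma$, and $|\phi*\tau|\le Cm_V(\cdot,1)\le Cb$ on $\Delta_2$. The operator $M_2$ is bounded on $L^p$ uniformly for $p\ge4$. So (6) and (10) give
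$$\|\phi_\delta*\tau\|_{L^p(\Delta_2)}\le Cp\,\|b\|_p .$$

Let $x\in\Delta_1$ and $\delta\le r\le1$. Apply Lemma 4 with $\varphi=\phi*\phi_{\delta/r}$, whose $C^1$ norm is uniformly bounded. Since $\varphi_r=\phi_r*\phi_\delta$,
$$|\langle V_\perp\rangle_{T(x,r)}|\le CM\big(\mathbf 1_{\Delta_2}(\phi_\delta*\tau)\big)(x)+Cb(x).$$
This bounds $\bar E_\parallel$ and $\bar J_\perp$. By (7) and the invertibility of $\bar A_{\perp\perp}$,
$$m\le|\bar E|+\beta\le C\big(|\bar E_\parallel|+|\bar J_\perp|+|\bar H|+\Gamma\big).$$
Taking the supremum in $r$ and then the $L^p(\Delta_1)$ norm proves (9).

*Step 3: absorption.* Return to the hypotheses of the proposition, and rescale so that $x_0=0$ and $R=1$. Put
$$K=m(0,4)+\|\mathfrak h\|_p,\qquad\Theta(s)=\|n_\delta\|_{L^p(\Delta_s)}\quad(1\le s\le2).$$
The function $n_\delta$ is bounded on $\Delta_2$, so $\Theta(2)<\infty$.

Given $1\le s<s'\le2$, let $\rho=(s'-s)/8$. Scales $r\ge\rho$ contribute at most $C\rho^{-\sigma}K$ to $n_\delta$. Cover $\Delta_s$ by at most $C\rho^{-d}$ balls $\Delta(x_i,\rho)$, with $x_i\in\Delta_s$, whose fourfold dilates have bounded overlap. If $\delta<\rho$, the rescaled form of (9) gives
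$$\Big\|\sup_{\delta\le r\le\rho}m(\cdot,r)\Big\|_{L^p(\Delta(x_i,\rho))}\le Cp\Big(\kappa\|n_\delta\|_{L^p(\Delta(x_i,4\rho))}+\rho^{d/p-\sigma}m(0,4)+\|\mathfrak h\|_p\Big).$$
Take the $\ell^p$ norm in $i$. Since $d/p\le\sigma$,
$$\Theta(s)\le C_3\,p\kappa\,\Theta(s')+Cp\,(s'-s)^{-\sigma}K .$$
Choose $c_0$ so that $C_3c_0\le2^{-\sigma-1}$. Iteration along $s_k=2-2^{-k}$ gives $\Theta(1)\le CpK$. Finally let $\delta\to0$. ∎

## 5. Proof of Theorem 1

Constants may now depend on $p$ and $q$. The hypotheses on $A$ also hold for $A^*$.

### 5.1. Regularity and Neumann problems for $4\le p\le q$

Let $u$ be an energy solution whose datum has finite norm.

- For $(R)_p$, let $U\in\mathcal E$ be harmonic with trace $f$. Then $w=u-U$ is a solution in case D with source $H=-A\nabla U$.
- For $(N)_p$, let $U\in\mathcal E$ be harmonic with Neumann datum $g$. Then $w=u$ is a solution in case N with source $H=\nabla U$.

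In both cases $F=\nabla U$ is the Poisson extension of a function $F_0$. By the boundedness of the Riesz transforms, $\|F_0\|_p$ is at most $C\|\nabla f\|_p$ or $C\|g\|_p$, respectively.

We have $\mathcal NF\le CM_2(MF_0)$. By Lemma 3 and Poincaré's inequality,
$$\mathcal Co_F\le C\,\mathcal C(t\nabla F)\le CM_2F_0 .$$
For the last step, given a ball $\Delta\ni x$, use the $L^2$ square function estimate for $\mathbf 1_{2\Delta}F_0$. The rest of $F_0$ contributes at most $C(t/r(\Delta))MF_0(x)$ to $t|\nabla F|$ above $\Delta$.

Since $o_{AF}\le\Lambda o_F+\alpha m_F$, estimates (3) and (4) give $\|\mathfrak h\|_p\le C\|F_0\|_p$. Now let $R\to\infty$ in Proposition 7. The first term on its right side is at most $CR^{d/p-\sigma}\|\nabla w\|_2$, which tends to $0$. Hence $\|\tilde N\nabla u\|_p\le C\|F_0\|_p$.

### 5.2. Decay away from the source

Put $\gamma=d+1-d/q$. Then $\gamma>d$ and $\sigma-\gamma=d/q-\sigma<0$.

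**Lemma 8.** *Let $w\in\mathcal V$ be a solution in $\Omega$ with source $H$ supported in $T_1$, where $\|H\|_2\le1$. Then*
$$\|\nabla w\|_{L^2(\Omega\setminus T_R)}\le CR^{\sigma-\gamma}\qquad(R>0),\tag{11}$$
$$\big\langle(\mathcal N^{R/8}\nabla w+\tilde N\nabla w)^q\big\rangle^{1/q}_{\Delta_{2R}\setminus\Delta_R}\le CR^{-\gamma}\qquad(R\ge2).\tag{12}$$

*Proof.* For $R\le8$, (11) follows from the energy estimate. Let $R>8$, and let $G$ be supported outside $T_R$ with $\|G\|_2=1$. Let $v\in\mathcal V$ be the solution for $A^*$ with source $G$. It is homogeneous in $T_R$, so Proposition 7 gives
$$m_{\nabla v}(0,1)\le C\inf_{\Delta_1}\mathcal N^{R/4}\nabla v\le CR^{d/q}m_{\nabla v}(0,R)\le CR^{d/q-\sigma}.$$
Since $\int G\cdot\overline{\nabla w}=\int\nabla v\cdot\overline H$, duality gives (11).

If $R\ge2$ and $|x_0|\ge R$, then $T(x_0,R/2)$ is disjoint from $T_{R/2}$. So $w$ is homogeneous there, and $m_{\nabla w}(x_0,R/2)\le CR^{-\gamma}$. Proposition 7 and a covering give the bound for $\mathcal N^{R/8}\nabla w$.

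This also controls the Whitney balls $W(y,t)$ with $t\le R/16$ in the definition of $\tilde N$. For $t>R/16$, the ball $W(y,t)$ lies outside $T_{t/2}$. By (11), its contribution is at most $Ct^{-\gamma}\le CR^{-\gamma}$. ∎

### 5.3. The Dirichlet problem

By translation, dilation and duality, it suffices to prove
$$\Big|\int h\cdot\overline u\Big|\le C\inf_{\Delta_1}M_{q'}f$$
for $h$ supported in $W(0,1/2)$ with $\|h\|_2=1$.

The field $H=(0,\int_t^\infty h(x,s)\,ds)$ is supported in $T_1$ and has $\|H\|_2\le1$. Let $v\in\mathcal V_D$ be the solution for $A^*$ with source $H$. Then
$$\int A^*\nabla v\cdot\overline{\nabla\varphi}=\int h\cdot\overline\varphi\qquad(\varphi\in\mathcal V_D).\tag{13}$$
In particular $v$ is homogeneous in every $T(x,1/4)$. Let $k=\mathcal N^{1/16}\nabla v$. Proposition 7 gives $\|k\|_{L^q(\Delta_2)}\le C$. Together with (12), this yields
$$\int k|f|\le C\sum_{j\ge1}2^{j(d-\gamma)}\langle|f|^{q'}\rangle^{1/q'}_{\Delta_{2^j}}\le C\inf_{\Delta_1}M_{q'}f .$$

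It remains to show that $|\int h\cdot\overline u|\le C\int k|f|$. For $R\ge2$, let $\eta$ be a cutoff equal to $1$ on $T_R$ and $0$ outside $T_{2R}$, with $|\nabla\eta|\le C/R$. For small $\varepsilon$, take $\varphi=\min(1,t/\varepsilon)\,\eta u$ in (13):
$$\int h\cdot\overline u=\int\min(1,t/\varepsilon)\,\nabla v\cdot\overline{A\nabla(\eta u)}+\frac1\varepsilon\int_{t<\varepsilon}(A^*\nabla v)_\perp\cdot\overline{\eta u}.$$

By Fubini and Cauchy–Schwarz, the last term is bounded by $C\int_{\Delta_{3R}}k\,m_u(\cdot,\varepsilon)$. As $\varepsilon\to0$, we have $m_u(\cdot,\varepsilon)\to|f|$ in $L^2_{\rm loc}$. So this term contributes at most $C\int k|f|$ in the limit.

The first term tends to $\int\nabla v\cdot\overline{A\nabla(\eta u)}$. Subtract $\int\nabla(\eta v)\cdot\overline{A\nabla u}=0$. What remains is bounded by
$$\frac CR\int_{S_R}\big(|\nabla v||u|+|v||\nabla u|\big),\qquad S_R=T_{2R}\setminus T_R .$$
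Since $v$ has zero trace, Poincaré's inequality gives $\|v\|_{L^2(S_R)}\le CR\|\nabla v\|_{L^2(S_R)}$. Applied to $u$ on the cylinders $T_{2^j}$, it gives $\|u\|_{L^2(T_{2R})}\le C_uR^\sigma\log R$, because $\sigma\ge1$. By (11), the displayed expression is $O(R^{d/q-1}\log R)$. Letting $R\to\infty$ proves part 3.

### 5.4. Regularity and Neumann problems for $d/\gamma<p<4$

Let $(s,h)=(1,f)$ for the regularity problem and $(s,h)=(0,g)$ for the Neumann problem. The map $h\mapsto\nabla u$ is bounded from $\dot H^{s-1/2}$ to $L^2(\Omega)$. Put $\mathcal Th=\tilde N\nabla u$.

*Atoms.* Suppose that $h\in C^1$ is supported in a ball $\Delta$, that $\|\nabla^sh\|_4\le|\Delta|^{1/4}$, and that $\int h=0$ if $s=0$. We claim that
$$\int(\mathcal Th)^r\le C|\Delta|\qquad(d/\gamma<r\le1).\tag{14}$$
Rescale so that $\Delta=\Delta_1$.

If $s=1$, then $w=u-h(x)\chi(t)\in\mathcal V_D$ has source $-A\nabla(h\chi)$, supported in $T_1$. If $s=0$, the trace and Poincaré inequalities give $|\int h\cdot\overline{\varphi(\cdot,0)}|\le C\|\nabla\varphi\|_{L^2(T_1)}$. By the Riesz representation theorem, $w=u$ then has a source supported in $T_1$.

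In both cases the source has norm at most $C$, and $\mathcal Th=\tilde N\nabla w$ outside $\Delta_8$. Use the $L^4$ estimate of §5.1 on $\Delta_8$, and (12) outside it. Since $\sum_j2^{j(d-r\gamma)}<\infty$, we obtain (14).

*Decomposition.* Take a sufficiently smooth, compactly supported orthonormal wavelet basis $\{w_Q\}$ indexed by dyadic cubes. We suppress the index for the finitely many wavelet types. Write
$$h=\sum_Qc_Q\,\ell(Q)^sw_Q,\qquad S=\Big(\sum_Q|c_Q|^2\frac{\mathbf 1_Q}{|Q|}\Big)^{1/2}.$$
The standard wavelet characterizations [FJW, Me] state that
$$\|h\|_{\dot H^{s-1/2}}^2\approx\sum_Q\ell(Q)|c_Q|^2,\qquad\|\nabla^sh\|_{H^r}\approx\|S\|_r\quad(d/\gamma<r\le4),$$
where $H^r=L^r$ for $r>1$. We must show that $\|\mathcal Th\|_p\le C\|S\|_p$. By convergence in $\dot H^{s-1/2}$ and Fatou's lemma, we may assume that only finitely many $c_Q$ are nonzero.

Let $O_k=\{S>2^k\}$. Partition the cubes with $c_Q\ne0$ into the families
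$$\mathcal D_k=\{Q:\ |Q\cap O_k|>|Q|/2\ge|Q\cap O_{k+1}|\},$$
and let $h=\sum_kh_k$ be the corresponding decomposition. For every dyadic cube $I$,
$$\sum_{Q\in\mathcal D_k,\,Q\subset I}|c_Q|^2\le2\int_{I\setminus O_{k+1}}S^2\le8\cdot4^k|I| .$$
Expanding the square and using this bound twice gives
$$\int\Big(\sum_{Q\in\mathcal D_k,\,Q\subset I}|c_Q|^2\frac{\mathbf 1_Q}{|Q|}\Big)^2\le C2^{4k}|I| .$$
The maximal cubes $I$ of $\mathcal D_k$ are disjoint and have total measure at most $2|O_k|$. The part of $h_k$ belonging to each such $I$ is $C2^k$ times an atom on a ball of measure comparable to $|I|$. Also $\|\nabla^sh_k\|_4^4\le C2^{4k}|O_k|$. So (14) and §5.1 give
$$\|\mathcal Th_k\|_r^r\le C2^{kr}|O_k|\qquad\text{for }d/\gamma<r\le1\text{ and for }r=4 .$$

Put $a_k=2^{kp}|O_k|$, so that $\sum a_k\approx\|S\|_p^p$. If $p\le1$, take $r=p$ and sum in $k$. If $1<p<4$, use $r=1$ for $k\ge j$ and $r=4$ for $k<j$:
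$$2^{jp}|\{\mathcal Th>2^j\}|\le C\sum_{k\ge j}2^{(j-k)(p-1)}a_k+C\Big(\sum_{k<j}2^{(k-j)(4-p)/4}a_k^{1/4}\Big)^4 .$$
Summing in $j$ with Young's inequality gives $\|\mathcal Th\|_p^p\le C\sum a_k$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Let $Q_0=[-\frac12,\frac12]^d$. Constants now depend only on $d$, except in qualitative finiteness statements.

**Lemma 9.** *Let $\varepsilon>0$ be small. Let $v$ be continuous and supported in $Q_0$, with $|v|\le\varepsilon$, and put $G(x)=x_1+v(x)$. Suppose that for each $x$ and each $0<t\le1/2$ there are numbers $c=c(x,t)$ and $c'$ with*
$$1\le|c|\le2t^{-1/4},\qquad\sup_{y\in\Delta(x,t)}|G(y)-cy_1-c'|\le\varepsilon t|c| .\tag{15}$$
*Put $c=1$ for $t>1/2$, and let $\Psi(x,t)=\chi(t)\,t\,(\phi_t*v)(x)$.*

*Then there are smooth matrices $A_1,A_2$, real if $v$ is real and equal to $I$ outside $K=[-2,2]^d\times[0,1]$, such that $(A_1\xi)_\perp=\xi_\perp$ and*
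$$|A_j-I|+t|\nabla A_j|\le C\varepsilon,\qquad|\nabla A_j|\le C\Big(\frac{|\nabla^3\Psi|}{|c|}+\varepsilon\Big),\qquad|A_1-I|\le C\big(|\nabla_x^2\Psi|+|\partial_t^2\Psi|\big).\tag{16}$$
*They satisfy (2) for every $1\le p<\infty$ such that $\sup_{t\le1/2}\|c(\cdot,t)\|_{L^p(Q_0)}=\infty$.*

*Proof.* Convolution with $\phi_t$ preserves affine functions. Subtract the affine function in (15) and differentiate the kernel. This gives
$$|1+\partial_1\partial_t\Psi-c|+|\nabla_*^2\Psi|+t|\nabla^3\Psi|\le C\varepsilon|c|,\tag{17}$$
where $\nabla_*^2$ collects all second derivatives except $\partial_1\partial_t$. For $t>1/2$, (17) follows from $|v|\le\varepsilon$. In the same way, $|\phi_t*\partial_1G-c|\le C\varepsilon|c|$ for $t\le1/2$.

*Construction.* We choose a unit vector $\mathbf e$ and a real harmonic function $u_0\in\mathcal E$.

- For $A_1$, let $\mathbf e=\mathbf e_\perp$. Let $u_0$ have a nonzero, nonnegative trace $f_0\in C_c^\infty$ that vanishes near $0$.
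- For $A_2$, let $\mathbf e=\mathbf e_1$. Let $u_0$ have a nonzero Neumann datum in $C_c^\infty$ that is odd in $x_1$, nonnegative for $x_1>0$, and zero near $0$.

The explicit kernels show that $\partial_{\mathbf e}u_0(0)\ne0$. After dilating and multiplying by a constant, we may assume that $|\partial_{\mathbf e}u_0-1|\le1/4$ and $|\nabla^2u_0|\le1$ on $K$, and that $f_0=0$ on $[-3,3]^d$. In the two cases define, respectively,
$$u=u_0+\partial_1\Psi,\qquad V=\nabla u_0+(\partial_1\partial_t\Psi)\,\mathbf e_\perp-(\partial_t^2\Psi)\,\mathbf e_1,$$
$$u=u_0+\partial_t\Psi,\qquad V=\nabla u_0+(\partial_1\partial_t\Psi)\,\mathbf e_1-(\partial_1^2\Psi)\,\mathbf e_\perp .$$
In both cases $\operatorname{div}V=0$, and $V-\nabla u$ involves only $\nabla_*^2\Psi$. By (17), $|\partial_{\mathbf e}u-c|\le|c|/2$ on $K$. Set
$$A\xi=\xi+(\xi\cdot\mathbf e)\,\frac{V-\nabla u}{\partial_{\mathbf e}u}\quad\text{on }K,\qquad A=I\quad\text{elsewhere}.$$
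Then $A$ is smooth and $A\nabla u=V$. In the first case $V-\nabla u=-(\partial_t^2\Psi)\mathbf e_1-\nabla_x\partial_1\Psi$ is tangential. The bounds (16) follow from (17).

Since $|\nabla^2\Psi|\le Ct^{-1/4}$, the function $u$ is an energy solution. As $t\to0$, we have $\partial_1\Psi\to0$ and $\partial_t\Psi\to v$ uniformly. So in the first case $u$ has trace $f_0$, and in the second it has the same Neumann datum as $u_0$.

*Failure of $(R)_p$ and $(N)_p$.* On $K$ we have $t|\nabla\partial_{\mathbf e}u|\le C|\partial_{\mathbf e}u|$. So the values of $|\partial_{\mathbf e}u|$ on each Whitney ball in $K$ are comparable. Hence $|c(x,t)|\le C\tilde N\nabla u(x)$ for $x\in Q_0$ and $t\le1/2$. Thus $\tilde N\nabla u\notin L^p$, although the data belong to $H^1\cap L^\infty$.

*Failure of $(D)_{p'}$.* Suppose that $(D)_{p'}$ holds for $A_1^*$. The normal trace of $V$ is
$$\tau=\partial_tu_0(\cdot,0)-1+\partial_1G .$$
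Let $w$ be the energy solution for $A_1^*$ with trace $f\in C_c^\infty((-2,2)^d)$, and let $U=f_0(x)\chi(t)$. Since $u-U\in\mathcal V_D$, and $A_1=I$ on the support of $U$,
$$-\langle\tau,\overline f\rangle=\int A_1\nabla u\cdot\overline{\nabla w}=\int\nabla U\cdot\overline{\nabla w}.$$
Near the support of $U$, the function $w$ is harmonic and has zero trace. By odd reflection and interior estimates, the right side is at most $C\|w\|_{L^1(T_R)}$ for a fixed $R$. This is at most $C\|\tilde Nw\|_{p'}\le C\|f\|_{p'}$.

Take $f=\phi_t*f_1$ with $f_1$ supported in $Q_0$. By duality, $\phi_t*\tau$ is bounded in $L^p(Q_0)$ for $t\le1/2$. The same is then true of $\phi_t*\partial_1G$ and of $c(\cdot,t)$, a contradiction. ∎

### Proof of Theorem 2(a)

Fix a smooth $\vartheta\ge0$ on $(0,\infty)$ that equals $\log(1/r)$ near $0$ and vanishes for $r\ge1/2$. Let
$$G(x)=x_1\exp(\varepsilon\vartheta(|x|)),\qquad c(x,t)=\exp(\varepsilon\vartheta(|x|+t)).$$
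If $|x|\ge2t$, then on $\Delta(x,t)$ we have $|\nabla G-c\,\mathbf e_1|+|x||\nabla^2G|\le C\varepsilon c$. If $|x|<2t$, put $r=|x|+t$. Then for $|y|\le r$,
$$|G(y)-cy_1|\le c|y|\big((r/|y|)^{C\varepsilon}-1\big)\le C\varepsilon ct .$$
So Lemma 9 applies, with $C\varepsilon$ in place of $\varepsilon$.

When $|x|\ge2t$, subtracting the first-order Taylor polynomial of $G$ gives $|\nabla^3\Psi|\le C\varepsilon c/|x|$. Hence (16) gives $|\nabla A_j|\le C\varepsilon/|X|$. Since $\int_{\mathbb R}t(x_1^2+t^2)^{-1}dx_1=\pi$, it follows that $\|\mu_{A_j}\|\le C\varepsilon^2$.

Near the origin, $c=(|x|+t)^{-\varepsilon}$. Its $L^p(Q_0)$ norm is unbounded as $t\to0$ when $\varepsilon=d/p$. ∎

### Proof of Theorem 2(b)

Let $\varrho=\sqrt{1+\varepsilon^2}$. Choose an integer $L\ge4$ so large that
$$\varrho\,(1-2/L)^d>1.\tag{18}$$
Divide each cube into $L^d$ congruent children. Call a child *inner* if it does not touch the boundary of its parent. Let $\mathcal G_0=\{Q_0\}$, and let $\mathcal G_{l+1}$ consist of the inner children of the cubes of $\mathcal G_l$.

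The function
$$\zeta(x)=\min\big\{\operatorname{dist}(x_1,\tfrac2L\mathbb Z),\ \operatorname{dist}(x,\mathbb R^d\setminus[0,1]^d)\big\}$$
is $1$-Lipschitz and bounded by $1/L$. It has gradient $\pm\mathbf e_1$ on each inner child of $[0,1]^d$.

Let $G_0=x_1$. Suppose inductively that $\nabla G_l=c_Q\mathbf e_1$ on each $Q\in\mathcal G_l$. With $x_Q$ the lower corner of $Q$, set
$$G_{l+1}=G_l+i\varepsilon\sum_{Q\in\mathcal G_l}c_QL^{-l}\zeta\big(L^l(x-x_Q)\big).$$
Passing to an inner child multiplies $c_Q$ by $1\pm i\varepsilon$. So $|c_Q|=\varrho^l$ on $\mathcal G_l$. The functions $G_l$ converge to a continuous function $G$, and
$$|G-G_l|\le2\varepsilon\varrho^lL^{-l-1}.$$
In particular $v=G-x_1$ is supported in $Q_0$, and $|v|\le\varepsilon$.

*Verification of (15).* Let $L^{-l-1}<2t\le L^{-l}$ and $\Delta=\Delta(x,t)$. If $\Delta$ misses $Q_0$, take $c=1$. Otherwise let $j\le l$ be the largest index such that $\Delta$ meets some $Q\in\mathcal G_j$, and take $c=c_Q$. Then $1\le|c|\le\varrho^l\le t^{-1/4}$.

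If $j\ge1$, then $\Delta$ lies in the parent of $Q$, because $Q$ is inner. There $|\nabla G_{j-1}-c\,\mathbf e_1|\le\varepsilon|c|$. Also $|\nabla(G_{j+1}-G_{j-1})|\le2\varepsilon|c|$. Hence
$$|\nabla G_{j+1}-c\,\mathbf e_1|\le3\varepsilon|c|\quad\text{on }\Delta,$$
and this is also true for $j=0$. On $\Delta$, the difference $G-G_{j+1}$ vanishes if $j<l$, and is at most $C\varepsilon t|c|$ if $j=l$.

Thus Lemma 9 applies with $C\varepsilon$ in place of $\varepsilon$, where $C$ does not depend on $L$. By (18),
$$\|c(\cdot,L^{-l}/2)\|_{L^1(Q_0)}\ge\varrho^l\sum_{Q\in\mathcal G_l}|Q|=\big(\varrho(1-2/L)^d\big)^l\longrightarrow\infty .$$
So (2) holds for all $1\le p<\infty$.

*The Carleson conditions.* Constants may now depend on $L$. Let $\Sigma\subset Q_0$ be the set of points near which $G$ is not affine. We claim that $\Sigma$ is porous, meaning that every ball contains a ball of comparable radius disjoint from $\Sigma$.

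It suffices to consider small balls. Such a ball contains a cube $I$ of comparable size from the $L$-adic grid generated by $Q_0$. Passing to a non-inner child if necessary, we may assume that $I$ belongs to no $\mathcal G_l$. Then either the interior of $I$ misses $Q_0$, or $I$ lies in a non-inner child of some $Q\in\mathcal G_j$. In the latter case $G=G_{j+1}$ on $I$, and this function is locally affine off a bounded number of hyperplanes. The claim follows.

Iterating porosity gives an $\eta>0$ such that
$$|\{x\in\Delta(x_0,r):\operatorname{dist}(x,\Sigma)\le2t\}|\le C(t/r)^\eta r^d\qquad(t<r).$$
Therefore $\mathbf 1_{\{\operatorname{dist}(x,\Sigma)\le2t\}}\,dx\,dt/t$ is a Carleson measure.

If $\operatorname{dist}(x,\Sigma)>2t$ and $t<1/3$, then on $W(x,t)$ the function $\Psi$ is the product of the vertical variable and an affine function of the horizontal variables. By (16), $A_1=I$ and $|\nabla A_2|\le C$ there. Also $A_j=I$ outside $K$, and $|A_j-I|+t|\nabla A_j|\le C_d\,\varepsilon$ everywhere. Hence $\mu_{A_1}$, $\mu_{A_2}$ and $\sup_{W(X)}|A_1-I|^2\,dX/t$ are Carleson measures. Replacing $\varepsilon$ by $\varepsilon/C_d$ finishes the proof. ∎
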